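\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\wM}{\widehat M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

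\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\title{Roelcke precompact Polish groups and Banach Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Roelcke precompact Polish groups have Property~(T) with respect to all reflexive Banach spaces of non-trivial type, and in particular with respect to all superreflexive spaces. This extends a theorem of Ibarluc\'ia on Hilbert spaces. After passing to the smallest cocompact normal subgroup, a single Kazhdan set with two elements works for all these spaces, with a constant that depends only on the type. The result becomes false if reflexivity is dropped, or if type is replaced by finite cotype.

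The proof has two independent parts. One is an explicit left-orderable group in which, for each Banach space of non-trivial type, some infinite subset has relative Property~(T). The other is a model-theoretic embedding of $\Aut(\Q,<)$ into any non-compact Roelcke precompact Polish group, along which the matrix coefficients of reflexive representations decay.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The subject of this paper is the rigidity of linear actions of large Polish groups on Banach spaces. For locally compact groups, Kazhdan's Property~(T) may be lost when Hilbert spaces are replaced by more general ones, and keeping it is usually a sign of higher rank. We will see that Roelcke precompact groups behave in this respect like higher rank groups, even when they contain no higher rank lattice.

\subsection*{Background}
A topological group $G$ is \emph{Roelcke precompact} if for each identity neighbourhood $U$ we have $G=UFU$ with $F$ finite. We abbreviate \emph{Polish Roelcke precompact} as \emph{PRP}. The infinite symmetric group $S_\infty$, the group $\Aut(\Q)$ of increasing bijections of the rationals, the unitary group of $\ell^2$, and the groups $\Aut(\mu)$ and $\Aut^*(\mu)$ of measure-preserving and of non-singular transformations of $[0,1]$ are all PRP.

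Property~(T) was proved by Bekka \cite{Bek} for the unitary group, and by Tsankov \cite{Tsa} and Evans--Tsankov \cite{ET} for oligomorphic groups. Ibarluc\'ia \cite{Iba} then proved it for all PRP groups. Writing $G^\circ$ for the smallest cocompact normal subgroup of $G$, he found, for non-compact $G$, a free subgroup of rank two in $G^\circ$ on which the unitary representations of $G^\circ$ without invariant unit vectors become multiples of the regular representation. His proof rests on an orthogonal decomposition, and so belongs to Hilbert space.

The Banach version of Property~(T) is due to Bader, Furman, Gelander and Monod \cite{BFGM}. By a \emph{representation} we mean a strongly continuous action by linear isometries on a Banach space $X$, and $X^G$ denotes the subspace of invariant vectors. The group $G$ has \emph{Property~$(T_X)$} if for every representation on $X$ there are a compact \emph{Kazhdan set} $K\subseteq G$ and $\epsilon>0$ such that
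$$\max_{g\in K}\nm{gx-x}\geq\epsilon\dist(x,X^G)\quad\text{for all }x\in X.$$
Lafforgue \cite{Laf} established this property for $\mathrm{SL}_3$ of a non-archimedean local field and all spaces of non-trivial type. For $\mathrm{SL}_3(\Z)$ and superreflexive spaces it is a theorem of Oppenheim \cite{Opp}, extended to all higher rank groups and their lattices by de Laat and de la Salle \cite{LS}. Yao \cite{Yao} has recently treated $\mathrm{SL}_3(\R)$ and spaces of non-trivial type.

We are not aware of a corresponding result for PRP groups, even for superreflexive spaces. For a group like $S_\infty$ one may try to restrict representations to a copy of a lattice. That route is closed in general: the subgroups of $\Aut(\Q)$ are left-orderable, and we know of no infinite left-orderable group with Property~(T).

\subsection*{Results and examples}
Our main result is the following.

\begin{main}\label{A}
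Let $G$ be a PRP group. There are $g_1,g_2\in G^\circ$ such that, for every representation of $G^\circ$ on a reflexive Banach space $X$ of type $p>1$ with constant $T$,
$$\max_{i=1,2}\nm{g_ix-x}\geq\epsilon\dist(x,X^{G^\circ})\quad\text{for all }x\in X,$$
where $\epsilon>0$ depends only on $p$ and $T$. Moreover, $G$ has Property~$(T_X)$ for all such $X$, with a compact Kazhdan set that does not depend on $X$.
\end{main}

Superreflexive spaces are reflexive and have non-trivial type, so they are all covered. The five groups listed above satisfy $G^\circ=G$, so each of them has a two-element Kazhdan set for the whole class. The elements $g_1,g_2$ are the images of two explicit matrices, which are the same for every $G$.

The construction also sharpens the unitary statement of \cite{Iba}.

\begin{main}\label{B}
Let $G$ be a non-compact PRP group. Every countable left-orderable group $\Delta$ embeds in $G^\circ$ in such a way that each unitary representation of $G^\circ$ without invariant unit vectors restricts to a multiple of the regular representation of $\Delta$. The subgroup generated by the elements $g_1,g_2$ of Theorem~\ref{A} is of this kind.
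\end{main}

No other countable group can appear here for all $G$, as the case $G=\Aut(\Q)$ shows.

One would like to remove reflexivity from Theorem~\ref{A}, or to replace non-trivial type by finite cotype. Both strengthenings are false.

\begin{main}\label{C}
\begin{enumerate}
\item If $Y$ has non-trivial type and is not superreflexive, then $\Aut(\Q)$ fails Property~$(T_X)$ for some $X$ finitely representable in $Y$. In particular, it fails Property~$(T_X)$ for a space $X$ of type $2$.
\item For every $q>2$, the group $S_\infty$ fails Property~$(T_X)$ for a separable reflexive space $X$ of cotype $q$.
\end{enumerate}
\end{main}

Let $\mathcal C(Y)$ be the class of Banach spaces whose finite-dimensional subspaces are almost isometric to quotients of subspaces of $Y$. For these classes we get a complete answer.

\begin{cor*}
All PRP groups have Property~$(T_X)$ for all reflexive $X\in\mathcal C(Y)$ if and only if $Y$ has non-trivial type. They all have it for all $X\in\mathcal C(Y)$ if and only if $Y$ is superreflexive.
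\end{cor*}

If we allow an infinite Kazhdan set, we can also treat many individual spaces of trivial type. Theorem~\ref{thm:exp} gives Property~$(T_X)$ for all PRP groups and every reflexive $X$ that admits a family of expanders, for example every reflexive Banach lattice of finite cotype. We leave two points undecided.

\begin{question*}
Do PRP groups have Property~$(T_X)$ for reflexive spaces of cotype $2$? Can $g_1,g_2$ in Theorem~\ref{A} be chosen to generate a free group?
\end{question*}

\subsection*{Main ideas}
We do not need a subgroup with Property~(T). It is enough to find a subgroup $\Gamma\leq G^\circ$ with two features. First, a vector that is almost fixed by the generators of $\Gamma$ should be almost fixed by an \emph{infinite subset} of $\Gamma$. This is relative Property~(T) for subsets, studied in the unitary setting by Cornulier \cite{Cor}. Second, all but finitely many elements of $\Gamma$ should move a given vector $x$ by nearly $\dist(x,X^{G^\circ})$ or more.

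The first feature is compatible with orderability. In Section~\ref{sec:group} we obtain it in a group of matrices over $\Z[t]$, using three abelian subgroups that pairwise generate nilpotent groups. Averaging a vector over boxes in the three subgroups improves its invariance, but only on smaller boxes. Taking commutators restores the size of the boxes and raises the degree in $t$. Repeating the two steps, we move to infinity in the group with summable errors. The scheme of a convergent sequence of averages is Lafforgue's \cite{Laf}, and its use with integer Heisenberg groups is Oppenheim's \cite{Opp}; triples of subgroups of this kind also appear in the work of Ershov and Jaikin-Zapirain \cite{EJ}. Where Oppenheim uses uniform convexity, we pass to Heisenberg groups of large dimension and use the law of large numbers, which characterizes non-trivial type \cite{Beck}.

The second feature comes from model theory. In Section~\ref{sec:models} we combine the independent amalgamation of models from \cite{Iba} with an Ehrenfeucht--Mostowski construction. That $\Aut(\Q)$ embeds in every non-compact PRP group is an observation of Ben Yaacov and Tsankov, recorded in \cite[\S3]{Iba}. What we add is that the embedding can be made to respect independence. The positive results are deduced in Section~\ref{sec:T}, and the counterexamples occupy Section~\ref{sec:limits}.

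\section{Preliminaries on Banach representations and stable independence}

\subsection{Representations}\label{ss:reps}
Banach spaces are real; a complex space is regarded as a real one. Let $(\varepsilon_i)$ be independent uniform signs. The space $X$ has \emph{type $p$ with constant $T$} if $\E\nm{\sum\varepsilon_ix_i}\leq T(\sum\nm{x_i}^p)^{1/p}$ for all finite families, and \emph{cotype $q$} if $(\sum\nm{x_i}^q)^{1/q}\leq C\,\E\nm{\sum\varepsilon_ix_i}$ for some constant $C$. The type is \emph{non-trivial} if $p>1$. By symmetrization, independent mean-zero random vectors $\xi_j$ of norm at most $c$ in a space of type $p$ satisfy
\begin{equation}\label{eq:lln}
\E\Big\|\frac1m\sum_{j=1}^m\xi_j\Big\|\leq 2cTm^{1/p-1}.
\end{equation}

Consider a representation of $G$, and let $w=gx-x$ and $v\in X^G$. The averages $\frac1N\sum_{k<N}g^k(w-v)$ tend to $-v$. Thus $\nm v\leq\nm{w-v}$ and $\nm w\leq2\nm{w-v}$. It follows that $X/X^G$ has no non-zero invariant vectors. It also follows that our definition of $(T_X)$ agrees with that of \cite{BFGM}, which asks that $X/X^G$ have no almost invariant vectors.

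We use three standard facts about a representation on a reflexive space $X$.
\begin{itemize}
\item The dual representation on $X^*$ is strongly continuous \cite{Meg}.
\item The closed convex hull of each orbit contains an invariant vector (Ryll-Nardzewski).
\item For bounded sequences $x_i\in X$ and $\varphi_j\in X^*$, the two iterated limits of $\ip{x_i,\varphi_j}$ agree whenever they exist.
\end{itemize}

\begin{rem}
For PRP groups it costs nothing to consider only isometries. A strongly continuous action by bounded operators is uniformly bounded on some identity neighbourhood $U$, by the Banach--Steinhaus theorem, and hence on $G=UFU$. It is then isometric for an equivalent norm.
\end{rem}

\subsection{Stable independence}\label{ss:ind}
We use continuous logic as in \cite{BBHU}. The following facts come from \cite{BT,Ben} and are collected in \cite[\S1.3]{Iba}. If $G$ is PRP, then $G/G^\circ$ is compact and $G^\circ=\Aut(M)$ for an $\aleph_0$-categorical metric structure $M$ satisfying $\acl(\emptyset)=\dcl(\emptyset)$, imaginaries included. We may take $M$ one-sorted, in a countable relational language. Every closed orbit $O$ of a continuous isometric action of $\Aut(M)$ on a complete metric space is an imaginary sort of $M$, with the same action. Invariant continuous functions on products of such sorts are formulas. We write $O(A)$ for the interpretation of $O$ in another model $A$.

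Fix a sufficiently saturated and homogeneous $\wM\succeq M$. A \emph{submodel} is a separable elementary substructure of $\wM$; all submodels are isomorphic to $M$. For submodels $A,B$ and $C\subseteq B$, we write $A\ind_CB$ if for every stable formula $\phi(x,y)$, possibly on imaginary sorts, and every $a$ from $A$, the function $\phi(a,\cdot)$ on $B$ is $\acl(C)$-definable. We omit $C$ when it is empty. By \cite[\S1.4]{Iba}, this relation is invariant under automorphisms, is preserved when $A$ and $B$ shrink, and satisfies the following.
\begin{itemize}
\item \emph{Existence:} given $A$ and $C\subseteq B$, some automorphism fixing $C$ pointwise sends $A$ to a submodel $A'$ with $A'\ind_CB$.
\item \emph{Transitivity:} if $C\subseteq B\subseteq B'$, $A\ind_CB$ and $A\ind_BB'$, then $A\ind_CB'$.
\item \emph{Symmetry:} if $C\subseteq A\cap B$ and $A\ind_CB$, then $B\ind_CA$.
\end{itemize}

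Take a representation of $\Aut(M)$ on a reflexive space $X$ with no non-zero invariant vectors, and closed orbits $O\subseteq X$ and $O'\subseteq X^*$. The pairing on $O\times O'$ is a formula, and it is stable by the double limit property. We call two submodels $A,B$ \emph{orthogonal} if the pairing vanishes on $O(A)\times O'(B)$ for all such $X$, $O$ and $O'$. The next lemma is the reflexive counterpart of a result of \cite[\S4.1]{Iba}.

\begin{lem}\label{lem:orth}
If $A\ind B$, then $A$ and $B$ are orthogonal.
\end{lem}
\begin{proof}
Let $\psi\in O'(B)$. Since $B\ind A$ and $\acl(\emptyset)=\dcl(\emptyset)$, the function $\ip{\cdot,\psi}$ on $O(A)$ is definable without parameters. As $O(A)$ is a closed orbit of $\Aut(A)$, this function is constant.

The closed convex hull of $O$ contains an invariant vector, which must be $0$. So for each $\eta>0$ there are $y_k\in O$ and convex weights $c_k$ with $\sup_{\psi'\in O'}|\sum c_k\ip{y_k,\psi'}|\leq\eta$. Since $A\simeq M$, we can find such $y_k$ in $O(A)$. By elementarity the bound then holds for all $\psi'\in O'(\wM)$. Taking $\psi'=\psi$ shows that the constant has modulus at most $\eta$.
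\end{proof}

\section{A left-orderable group with a rigid infinite subset}\label{sec:group}

This section uses neither model theory nor reflexivity.

\subsection{The group}
We work with matrices over $\Z[t]$ whose rows and columns are indexed by $\Z$. For $i\neq j$, let $e_{ij}(f)$ be the elementary matrix with entry $f$ in position $(i,j)$. With $[g,h]=ghg^{-1}h^{-1}$, we have
$$[e_{ij}(f),e_{jl}(f')]=e_{il}(ff')\quad\text{for distinct }i,j,l,$$
while $e_{ij}(f)$ and $e_{kl}(f')$ commute if $j\neq k$ and $i\neq l$. Let $\sigma$ be the shift matrix, so that $\sigma e_{ij}(f)\sigma^{-1}=e_{i+1,j+1}(f)$. We define
$$u=e_{01}(t)e_{64}(t),\qquad\Gamma=\ip{\sigma,u}.$$

\begin{lem}\label{lem:Gamma}
The group $\Gamma$ is left-orderable. For every finite $I\subseteq6\Z$ and all large $d\in6\Z$, it contains $e_{ij}(t^d)$ for all distinct $i,j\in I$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the group generated by all $e_{ij}(f)$ with $f\in t\Z[t]$. A non-trivial element of $\Lambda$ has the form $1+t^kY+O(t^{k+1})$, where $k\geq1$ and $Y$ is a non-zero integer matrix. Call it positive if the first non-zero entry of $Y$, in a fixed enumeration of $\Z^2$, is positive. Products of positive elements are positive, so $\Lambda$ is left-orderable. Hence so is the extension $\Lambda\rtimes\ip\sigma$, which contains $\Gamma$.

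Next, $[u,\sigma u\sigma^{-1}]=e_{02}(t^2)$ and $[u,\sigma^{-2}u\sigma^2]=e_{62}(t^2)$. By shifting and taking further commutators, $\Gamma$ contains $e_{k,k+2a}(t^{2a})$ and $e_{k,k-4a}(t^{2a})$ for all $k\in\Z$ and $a\geq1$. Given $i,j,d$, put $a=(d+i-j)/6$ and $l=j+4a$. For large $d$ we have $l>\max(i,j)$, and $[e_{il}(t^{l-i}),e_{lj}(t^{2a})]=e_{ij}(t^d)$.
\end{proof}

\begin{theorem}\label{thm:rel}
For all $p>1$ and $T\geq1$ there are an infinite set $\Omega\subseteq\Gamma$ and a constant $C_0$ with the following property. For every representation of $\Gamma$ on a space $X$ of type $p$ with constant $T$, and every $x\in X$,
$$\sup_{\gamma\in\Omega}\nm{\gamma x-x}\leq C_0\max(\nm{\sigma x-x},\nm{ux-x}).$$
\end{theorem}

The proof takes up the rest of the section. Choose integers $m$, then $r$, such that
\begin{equation}\label{eq:const}
16Tm^{1/p-1}<\tfrac12,\qquad10^5(mr)^82^{-r}\leq1,
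\end{equation}
and put $n=mr$. Fix disjoint sets $I_1,I_2,I_3\subseteq6\Z$ of size $n$. Below, $d$ is a multiple of $6$ large enough for Lemma~\ref{lem:Gamma} to apply to their union.

Let $A,B,C$ be the free abelian groups generated by the $e_{ij}(t^d)$ with $(i,j)$ in $I_1\times I_2$, $I_2\times I_3$ and $I_3\times I_1$, respectively. Each has $n^2$ \emph{standard generators}. Two distinct groups $U,V$ among them generate a nilpotent group. Its commutator subgroup $Z$ is central, and has $n^2$ standard generators of the form $e_{il}(t^{2d})$. For each of these, say $z$, there are standard generators $a_1,\dots,a_n$ of $U$ and $b_1,\dots,b_n$ of $V$ such that, after possibly inverting $z$,
\begin{equation}\label{eq:heis}
[a_j,b_j]=z,\qquad[a_j,b_k]=1\quad(j\neq k).
\end{equation}

Let $\Sigma_d(R)$ be the set of powers $a^h$, where $a$ is a standard generator of $A$, $B$ or $C$ and $|h|\leq R$. Put
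$$D_d(x,R)=\max_{g\in\Sigma_d(R)}\nm{gx-x}.$$
An integer of modulus at most $R^2$ can be written $Rh_1+h_0$ with $|h_0|,|h_1|\leq R$. Hence the powers $z^h$ of the central generators with $|h|\leq R^2$ are products of two commutators, that is, of $8$ elements of $\Sigma_d(R)$. These central generators are indexed by $I_1\times I_3$, $I_3\times I_2$ and $I_2\times I_1$. Applying the same argument to them, we obtain
\begin{equation}\label{eq:growth}
D_{4d}(x,R^4)\leq64\,D_d(x,R).
\end{equation}

\subsection{Averages in Heisenberg groups}
Elements of the group ring $\R[\Gamma]$ act on $X$, with operator norm $\nm\cdot$ at most their $\ell^1$-norm $\nm\cdot_1$. Write $[g]_R=\frac1R\sum_{k=0}^{R-1}g^k$, so that
\begin{equation}\label{eq:folner}
\nm{(1-g^h)[g]_R}_1\leq2|h|/R.
\end{equation}
Let $L$ be a large integer. The notation $o(1)$ refers to $L\to\infty$, with bounds that depend only on $L$, $m$ and $r$. If $U$ is one of the abelian groups above, we write $\bU_\beta$ for the product of the averages $[a]_{L^\beta}$ over its standard generators $a$.

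In the next two lemmas, $U$ and $V$ are distinct groups among $A,B,C$, and $\beta\in\{24,30\}$.

\begin{lem}\label{lem:centre}
If $z$ is a standard generator of $Z=[U,V]$ and $|h|\leq L^{2\beta-5}$, then
$$\nm{\bU_{30}\bV_\beta(1-z^h)}\leq2^{1-r}+o(1).$$
\end{lem}
\begin{proof}
Take $a_j,b_j$ as in \eqref{eq:heis}. We begin with the first $m$ indices. Put
$$\mathbf a=\prod_{j\leq m}[a_j]_{L^{30}},\qquad\mathbf b=\prod_{j\leq m}[b_j]_{L^\beta},\qquad W_1=\mathbf{ab},\qquad K=L^{\beta-2}.$$
Let $s\in\{1,K\}$ and $0\leq k<K$. Given a unit vector $x$, let $y=\mathbf b(1-z^{sk})x$, so that $\nm y\leq2$. Let $E=\frac1m\sum_{j\leq m}a_j^s$. By \eqref{eq:folner} we have $\nm{\mathbf a(1-E)}_1=o(1)$, whence $\nm{\mathbf ay}\leq\nm{Ey}+o(1)$.

If $b=\prod_{j\leq m}b_j^{\ell_j}$ with $0\leq\ell_j<KL$, then $\nm{by-y}=o(1)$, again by \eqref{eq:folner}. Therefore
$$\nm{Ey}\leq\nm{b^{-1}Eby}+o(1)=\Big\|\frac1m\sum_{j\leq m}z^{s\ell_j}a_j^sy\Big\|+o(1).$$
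Choose the $\ell_j$ independently and uniformly at random. The summands are then independent and have norm at most $2$. Their means $[z^s]_{KL}\,a_j^sy$ have norm at most $2/L$, because $y$ contains the central factor $1-z^{sk}$. Applying \eqref{eq:lln} to the centred summands gives
$$\nm{W_1(1-z^{sk})}\leq8Tm^{1/p-1}+o(1).$$
Every $h$ with $0\leq h<K^2$ is of the form $k+Kk'$ with $0\leq k,k'<K$. So, by \eqref{eq:const}, for large $L$ we have $\nm{W_1(1-z^h)}\leq\frac12$ for all these $h$. With $\zeta=[z]_{K^2}$, this gives $\nm{W_1(1-\zeta)}\leq\frac12$.

Define $W_2,\dots,W_r$ in the same way from the remaining blocks of $m$ indices. They commute with each other by \eqref{eq:heis}. Their product $W$ satisfies $\nm{W(1-\zeta)^r}\leq2^{-r}$. Now $1=(1-\zeta)^r+\zeta\sum_{i<r}(1-\zeta)^i$, and the last sum has $\ell^1$-norm less than $2^r$. Hence, for $|h|\leq K^2/L=L^{2\beta-5}$,
$$\nm{W(1-z^h)}\leq2^{1-r}+2^r\nm{(1-z^h)\zeta}_1=2^{1-r}+o(1).$$
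Finally, $\bU_{30}\bV_\beta$ is obtained from $W$ by multiplying on the left and on the right by probability measures, and these commute with $z$.
\end{proof}

From now on we abbreviate $D(y)=D_d(y,L^{48})$. Suppose $\mu\in\R[\Gamma]$ is supported on products of at most $k$ elements of $\Sigma_d(L^{48})$. If $\mu$ is a probability measure, then $\nm{\mu y-y}\leq kD(y)$. If $\mu$ has total mass zero, then
\begin{equation}\label{eq:mass0}
\nm{\mu y}\leq k\nm\mu_1D(y).
\end{equation}
Put $\delta=41n^42^{-r}$.

\begin{lem}\label{lem:pair}
For large $L$, if $v$ is a standard generator of $V$ and $|h|\leq L^{2\beta-36}$, then
$$\nm{(1-v^h)\bU_{30}\bV_\beta\,y}\leq\delta D(y)\quad\text{for all }y\in X.$$
\end{lem}
\begin{proof}
Let $S=(1-v^h)\bU_{30}\bV_\beta$ and $\bZ=\bZ_{2\beta-5}$. Applying Lemma~\ref{lem:centre} to the $n^2$ generators of $Z$ gives $\nm{S(1-\bZ)}\leq4n^22^{-r}+o(1)$.

For $g$ in the support of $\bU_{30}$ we have $v^hg=gv^hc$, where $c\in Z$ has coordinates of modulus at most $|h|L^{30}\leq L^{2\beta-6}$. By \eqref{eq:folner}, $\nm{(1-v^hc)\bV_\beta\bZ}_1=o(1)$. Averaging over $g$ gives $\nm{S\bZ}_1=o(1)$. Thus
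$$\nm S\leq4n^22^{-r}+o(1).$$

To pass from $\nm y$ to $D(y)$, let $\bH=\bU_{31}\bV_{31}\bZ_{62}$. It is supported on products of $n^2+n^2+8n^2$ elements of $\Sigma_d(L^{48})$, so $\nm{y-\bH y}\leq10n^2D(y)$. The commutation argument just used shows that $\nm{(1-g)\bH}_1=o(1)$ for every $g\in\Sigma_d(L^{30})\cap(U\cup V)$. Since $S$ has mass zero and is supported on products of $2n^2+1$ such elements, $\nm{S\bH}_1=o(1)$. By \eqref{eq:mass0}, $\nm{S\bH y}\leq o(1)D(y)$. Altogether,
$$\nm{Sy}\leq\nm S\,\nm{y-\bH y}+\nm{S\bH y}\leq(40n^42^{-r}+o(1))D(y).\qedhere$$
\end{proof}

\subsection{The iteration}
Fix $L$ large enough for Lemma~\ref{lem:pair} to hold, and such that $2(n^2+1)L^{-18}\leq\delta$. It depends only on $p$ and $T$. Let $\nu_d=\bA_{30}\bB_{30}\bC_{30}$.

\begin{prop}\label{prop:step}
For every $x\in X$,
$$\nm{\nu_dx-x}\leq3n^2D_d(x,L^{48})\quad\text{and}\quad D_{4d}(\nu_dx,L^{48})\leq\tfrac12D_d(x,L^{48}).$$
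\end{prop}
\begin{proof}
The first inequality is clear. Let $y_1=\bC_{30}x$ and $y_2=\bB_{30}y_1$. Then $D(y_i)\leq D(x)+2\nm{y_i-x}\leq5n^2D(x)$. Put $\kappa=5n^2\delta D(x)$. Let $a,b,c$ be standard generators of $A,B,C$, and let $|h|\leq L^{12}$.

By \eqref{eq:folner} and \eqref{eq:mass0}, $\nm{(1-a^h)\bA_{30}y_2}\leq\kappa$. By Lemma~\ref{lem:pair} for the pair $(A,B)$, also $\nm{(1-b^h)\bA_{30}\bB_{30}y_1}\leq\kappa$.

For $c$ we use the lemma twice. For the pair $(B,C)$ and $\beta=30$, it shows that the powers of the generators of $C$ with exponent at most $L^{24}$ move $y_2$ by at most $\kappa$. Hence $\nm{y_2-\bC_{24}y_2}\leq n^2\kappa$. For the pair $(A,C)$ and $\beta=24$, it then gives
$$\nm{(1-c^h)\bA_{30}y_2}\leq2n^2\kappa+\nm{(1-c^h)\bA_{30}\bC_{24}y_2}\leq3n^2\kappa.$$
We have shown that $D_d(\nu_dx,L^{12})\leq3n^2\kappa=615n^82^{-r}D(x)$. We conclude by \eqref{eq:growth} and \eqref{eq:const}.
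\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Fix $d$, and define $x_0=x$ and $x_{k+1}=\nu_{4^kd}\,x_k$. With $D=D_d(x,L^{48})$, Proposition~\ref{prop:step} gives
\begin{equation}\label{eq:cauchy}
D_{4^kd}(x_k,L^{48})\leq2^{-k}D,\qquad\nm{x_{k+1}-x_k}\leq3n^22^{-k}D.
\end{equation}
Thus $\nm{x_k-x}\leq6n^2D$ for all $k$. Every element of the infinite set $\Omega=\bigcup_k\Sigma_{4^kd}(L^{48})$ therefore moves $x$ by at most $13n^2D$. Finally, $D$ is at most $\max(\nm{\sigma x-x},\nm{ux-x})$ times the largest word length of an element of the finite set $\Sigma_d(L^{48})$.
\end{proof}

\section{Indiscernible systems of orthogonal models}\label{sec:models}

Let $M$ and $\wM$ be as in \S\ref{ss:ind}, with $M$ non-compact. We first need a one-sided version of the cairns of \cite{Iba}.

\begin{lem}\label{lem:cairn}
There are submodels $M_{ij}$, for integers $1\leq i\leq j$, such that $M_{i'j'}\subseteq M_{ij}$ whenever $i\leq i'\leq j'\leq j$, and $M_{1k}\ind M_{ij}$ whenever $k<i$.
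\end{lem}
\begin{proof}
Let $M_{11}$ be any submodel, and suppose the models with second index at most $j$ have been built. Put $B_i=M_{ij}$ for $i\leq j$, and $B_{j+1}=\emptyset$. We construct submodels $N_{j+1}\subseteq N_j\subseteq\dots\subseteq N_1$ with $B_i\subseteq N_i$ and
\begin{equation}\label{eq:chain}
N_i\ind_{B_i}B_{i-1}\qquad(2\leq i\leq j+1).
\end{equation}
Start with any $N_{j+1}$. Given $N_{j+1},\dots,N_i$ with $i\geq2$, use existence to move them all by an automorphism fixing $B_i$ pointwise, so that \eqref{eq:chain} holds for $i$. The instances of \eqref{eq:chain} with larger index are preserved. Then let $N_{i-1}$ be any submodel containing $N_i\cup B_{i-1}$.

By induction on $i$, transitivity and the inclusion $N_i\subseteq N_{i-1}$ give $N_i\ind_{B_i}B_1$. By symmetry, $B_1\ind_{B_i}N_i$, and hence $M_{1k}\ind_{B_i}N_i$ for $k<i$. If $i=j+1$, this says that $M_{1k}\ind N_i$. If $i\leq j$, the same follows by transitivity from $M_{1k}\ind B_i$. So we can set $M_{i,j+1}=N_i$.
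\end{proof}

The group $\Aut(\Q)$ carries the topology of pointwise convergence on the discrete set $\Q$. For subsets of $\Q$, we write $F<F'$ if $q<q'$ for all $q\in F$ and $q'\in F'$.

\begin{prop}\label{prop:EM}
There are an embedding of topological groups $\iota\colon\Aut(\Q)\to\Aut(M)$ and models $N_F\preceq M$, indexed by the non-empty finite sets $F\subseteq\Q$, such that:
\begin{enumerate}
\item $N_F\subseteq N_{F'}$ if $F\subseteq F'$, and $\bigcup_FN_F$ is dense in $M$;
\item $\iota(\alpha)N_F=N_{\alpha F}$, and the restriction of $\iota(\alpha)$ to $N_F$ depends only on $\alpha|_F$;
\item $N_F$ and $N_{F'}$ are orthogonal if $F<F'$.
\end{enumerate}
\end{prop}
\begin{proof}
For each $l\geq1$, take a countable uniformly dense set of formulas $\phi(x_1,\dots,x_l,y)$. For each of these and each $k\geq1$, introduce an $l$-ary function symbol $f_{\phi,k}$. A \emph{term over} a set $J$ is a formal term built from these symbols and from variables $v_j$, $j\in J$. Its \emph{support} is the non-empty finite set of indices of its variables.

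Let $P$ be the set of positive integers. To each term $\tau$ over $P$ we assign an element $a_\tau\in M_{ij}$, where $i$ and $j$ are the least and greatest points of its support. As $M$ is not compact, we can choose the elements $a_{v_j}\in M_{jj}$ at mutual distance at least some $\eta>0$. For $\tau=f_{\phi,k}(\tau_1,\dots,\tau_l)$, the elements $a_{\tau_1},\dots,a_{\tau_l}$ lie in $M_{ij}\preceq\wM$. So we can choose $a_\tau\in M_{ij}$ with
\begin{equation}\label{eq:skolem}
\phi(a_{\tau_1},\dots,a_{\tau_l},a_\tau)\leq\inf_y\phi(a_{\tau_1},\dots,a_{\tau_l},y)+1/k.
\end{equation}
No continuity is required of these choices.

Fix a non-principal ultrafilter $\omega$ on $P$. For $F=\{q_1<\dots<q_k\}\subseteq\Q$, the iterated limit $\lim_{h(q_1)\to\omega}\cdots\lim_{h(q_k)\to\omega}$ defines an ultrafilter on $P^F$, which concentrates on increasing maps $h$. These ultrafilters are compatible with restrictions, so they are the images of a single ultrafilter $\mathcal U$ on $P^\Q$. For a term $\tau$ over $\Q$, let
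$$b_\tau=(a_{h(\tau)})_{h\in P^\Q}\in\wM^{\mathcal U},$$
where $h(\tau)$ is obtained by substituting $v_{h(q)}$ for each $v_q$. By the definition of $\mathcal U$, the families $(b_\tau)_\tau$ and $(b_{\alpha(\tau)})_\tau$ have the same type for every $\alpha\in\Aut(\Q)$.

Let $N$ be the closure of the set of all $b_\tau$, and $N_F$ the closure of the set of those with support in $F$. The inequalities \eqref{eq:skolem} hold for the $b_\tau$ by \L o\'s's theorem. By the Tarski--Vaught test, $N$ and the $N_F$ are elementary substructures of $\wM^{\mathcal U}$. Since $N$ is separable, we may identify it with $M$.

The map $b_\tau\mapsto b_{\alpha(\tau)}$ extends to an automorphism $\iota(\alpha)$ of $N$, and (1) and (2) are clear. The homomorphism $\iota$ is continuous, because each $b_\tau$ has an open stabilizer. It is an embedding, because the $b_{v_q}$ are $\eta$-separated.

Finally, $N_F$ is contained in the ultraproduct of the models $M_{h(\min F),h(\max F)}$. If $F<F'$, then for $\mathcal U$-almost every $h$ the models attached to $F$ and to $F'$ are independent, by Lemma~\ref{lem:cairn}. So they are orthogonal, by Lemma~\ref{lem:orth}. Orthogonality asserts the vanishing of certain formulas on a product of sorts of the two models, and thus passes to the ultraproducts. This proves (3).
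\end{proof}

\section{Banach Property (T) for Roelcke precompact groups}\label{sec:T}

Let $G$ be a PRP group. If $G$ is compact then $G^\circ$ is trivial, and only \eqref{eq:compact} below is needed. Otherwise $G^\circ=\Aut(M)$ with $M$ non-compact, and we fix $\iota\colon\Aut(\Q)\to G^\circ$ as in Proposition~\ref{prop:EM}.

\subsection{From orthogonality to displacement}

\begin{prop}\label{prop:mix}
Consider a representation of $G^\circ$ on a reflexive space $X$. For every $x\in X$ and $\eta>0$ there is a finite set $F\subseteq\Q$ such that
$$\nm{\iota(\alpha)x-x}\geq\dist(x,X^{G^\circ})-\eta\quad\text{whenever }\alpha F\cap F=\emptyset.$$
\end{prop}
\begin{proof}
Passing to the quotient by $X^{G^\circ}$, we may assume that there are no non-zero invariant vectors. Take a functional $\varphi$ of norm at most one with $\ip{x,\varphi}=\nm x$. Let $O$ and $O'$ be the closed orbits of $x$ and $\varphi$. By Proposition~\ref{prop:EM}(1) there are $F$, $y\in O(N_F)$ and $\psi\in O'(N_F)$ so close to $x$ and $\varphi$ that $|\ip{gx,\varphi}-\ip{gy,\psi}|\leq\eta$ for all $g\in G^\circ$. It suffices to prove that $\ip{\iota(\alpha)y,\psi}=0$ when $\alpha F\cap F=\emptyset$.

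The number $c(\alpha,\beta)=\ip{\iota(\alpha)y,\iota(\beta)\psi}$ depends only on the relative position of $\alpha F$ and $\beta F$ in $\Q$. By orthogonality, it is zero when $\alpha F<\beta F$. Any position in which the two sets are disjoint is reached from this one by exchanging adjacent points $a\in\alpha F$ and $b\in\beta F$, one pair at a time.

Such an exchange does not alter $c$. Indeed, choose $a_1<b_1<a_2<b_2<\cdots$ strictly between $a$ and $b$. Let $\alpha_iF$ be $\alpha F$ with $a$ replaced by $a_i$, and let $\beta_jF$ be $\beta F$ with $b$ replaced by $b_j$. Then $c(\alpha_i,\beta_j)$ takes one of the two values in question when $i\leq j$, and the other when $i>j$. They are equal by the double limit property.
\end{proof}

\subsection{Kazhdan sets with two elements}
A countable left-ordered group $\Delta$ acts freely on the lexicographic product $\Delta\times\Q$, which is isomorphic to $(\Q,<)$. In this way we view $\Delta$ as a subgroup of $\Aut(\Q)$. By freeness, for each finite $F$ only finitely many $\gamma\in\Delta$ satisfy $\gamma F\cap F\neq\emptyset$.

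\begin{proof}[Proof of Theorem~\ref{A}]
Take $\Delta=\Gamma$, $g_1=\iota(\sigma)$ and $g_2=\iota(u)$. Let $\Omega$ and $C_0$ be given by Theorem~\ref{thm:rel}. As $\Omega$ is infinite, Proposition~\ref{prop:mix} yields
$$\dist(x,X^{G^\circ})\leq\sup_{\gamma\in\Omega}\nm{\iota(\gamma)x-x}\leq C_0\max_{i=1,2}\nm{g_ix-x}.$$

Now consider a representation of $G$. Since $G$ is Polish, some compact set $K_0\subseteq G$ maps onto the compact group $G/G^\circ$ \cite[IX, \S2, Proposition~18]{Bou}. This group acts on $X^{G^\circ}$. The Haar average of $y\in X^{G^\circ}$ is $G$-invariant, and lies within $\max_{g\in K_0}\nm{gy-y}$ of $y$. Approximating $x$ by such $y$, we get
\begin{equation}\label{eq:compact}
\dist(x,X^G)\leq3\dist(x,X^{G^\circ})+\max_{g\in K_0}\nm{gx-x}.
\end{equation}
So $K_0\cup\{g_1,g_2\}$ is a Kazhdan set for $G$.
\end{proof}

\begin{rem}
The proof also produces a Kazhdan projection. By \eqref{eq:cauchy}, the finitely supported probability measures $\nu_{4^kd}\cdots\nu_{4d}\nu_d$ converge in operator norm, at an exponential rate that depends only on $p$ and $T$. The limit $\Pi$ fixes $X^{G^\circ}$ pointwise. The displacement of $\Pi x$ under $\Sigma_{4^kd}(L^{48})$ tends to zero, so $\Pi x\in X^{G^\circ}$ by Proposition~\ref{prop:mix}.
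\end{rem}

\begin{proof}[Proof of Theorem~\ref{B}]
By Proposition~\ref{prop:mix}, a unitary representation of $G^\circ$ without invariant unit vectors has no $\iota(\Aut(\Q))$-invariant unit vectors either. By Tsankov's classification \cite{Tsa}, every unitary representation of $\Aut(\Q)$ is a direct sum of representations $\ell^2([\Q]^k)$, where $[\Q]^k$ is the set of $k$-element subsets of $\Q$. In our case only $k\geq1$ occurs. An increasing map that preserves a finite set fixes it pointwise. Hence $\Delta$ acts freely on each of these sets $[\Q]^k$, and $\ell^2([\Q]^k)$ is a multiple of its regular representation.
\end{proof}

\subsection{Compact Kazhdan sets from expanders}
Say that $X$ \emph{admits expanders} if there are a constant $c$ and arbitrarily large finite connected graphs $H$ of uniformly bounded degree such that every map $f\colon H\to X$ satisfies
$$\frac1{|H|^2}\sum_{v,w\in H}\nm{f(v)-f(w)}\leq c\max_{v\sim w}\nm{f(v)-f(w)}.$$
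Besides spaces of non-trivial type \cite{Laf}, this holds for Banach lattices of finite cotype; see \cite{Oza}, and \cite[Corollary~1.2]{Pol} for a quantitative statement.

\begin{theorem}\label{thm:exp}
If $X$ is reflexive and admits expanders, then every PRP group has Property~$(T_X)$.
\end{theorem}
\begin{proof}
Let $k$ bound the degrees. Choose non-empty finite sets $F_0\subseteq F_1\subseteq\cdots$ with union $\Q$, such that each of the $|F_i|+1$ intervals of $\Q\setminus F_i$ contains at least $k|F_i|$ points of $F_{i+1}$. The set
$$K=\{\alpha\in\Aut(\Q):\alpha F_i\cup\alpha^{-1}F_i\subseteq F_{i+1}\text{ for all }i\}$$
is compact.

Given one of the graphs $H$, we define increasing maps $\alpha_v\colon\Q\to\Q$ for $v\in H$, by induction on the sets $F_i$. Begin with pairwise disjoint images $\alpha_vF_0$. At the next stages, extend $\alpha_v$ from $F_i$ to $F_{i+1}$ so that its image contains $\alpha_wF_i$ for every neighbour $w$ of $v$. The choice of $F_{i+1}$ leaves room for this. For the remaining values, use rationals that have not yet been used for any vertex.

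Since $H$ is connected, all the $\alpha_v$ have the same image. Identifying that image with $\Q$, we may assume that $\alpha_v\in\Aut(\Q)$. If $v\sim w$, then $\alpha_v^{-1}\alpha_w\in K$. Each point of $\alpha_vF_i$ was first used at a vertex within distance $i$ of $v$. Hence $\alpha_vF_i\cap\alpha_wF_i=\emptyset$ when $v$ and $w$ are at distance more than $2i$.

Now fix a representation of $G$ on $X$, a vector $x$ and $\eta>0$. Choose $i$ so that $F_i$ contains the set $F$ of Proposition~\ref{prop:mix}, and let $f(v)=\iota(\alpha_v)x$. Then $\nm{f(v)-f(w)}\geq\dist(x,X^{G^\circ})-\eta$ for pairs at distance more than $2i$. The proportion of such pairs tends to one as $|H|\to\infty$. Therefore
$$\dist(x,X^{G^\circ})\leq c\max_{\alpha\in K}\nm{\iota(\alpha)x-x},$$
and we conclude by \eqref{eq:compact}.
\end{proof}

\section{Counterexamples}\label{sec:limits}

\subsection*{The case of non-reflexive spaces}
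The following construction is a spreading model in the sense of Brunel and Sucheston \cite{BS}, indexed by the rationals.

\begin{proof}[Proof of Theorem~\ref{C}(1)]
Replacing $Y$ by a space finitely representable in it, we may assume that $Y$ is non-reflexive, of type $p>1$ with constant $T$. By James's criterion \cite{Jam1}, there are $\theta>0$ and sequences $(y_j)$, $(\varphi_i)$ in the unit balls of $Y$ and $Y^*$ such that $\ip{y_j,\varphi_i}$ is $\theta$ for $i\leq j$ and $0$ for $i>j$. For $q_1<\dots<q_k$ in $\Q$, and a fixed non-principal ultrafilter $\omega$, set
$$\Big\|\sum_ic_i\delta_{q_i}\Big\|=\lim_{j_1\to\omega}\cdots\lim_{j_k\to\omega}\Big\|\sum_ic_iy_{j_i}\Big\|.$$
The tail sums $\tau_q(\sum c_s\delta_s)=\sum_{s\geq q}c_s$ are functionals of norm at most $1/\theta$, so this is a norm. The completion $X$ is finitely representable in $Y$ and carries a representation of $\Aut(\Q)$. If $v\in X$ is invariant, then $\tau_q(v)$ does not depend on $q$. It also tends to $0$ as $q\to+\infty$, so it vanishes.

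Let $K\subseteq\Aut(\Q)$ be compact. The sets $Kq$ and $K^{-1}q$ are finite, so we can choose $q_1,\dots,q_N$ such that the sets $J_i=\{q_i\}\cup Kq_i$ satisfy $J_1<\dots<J_N$. The vector $x=\frac1N\sum\delta_{q_i}$ has $\tau_{q_1}(x)=1$, and thus $\dist(x,X^{\Aut(\Q)})\geq\theta$.

For $\alpha\in K$, let $w_i=\delta_{q_i}-\delta_{\alpha q_i}$. Deleting a term from a linear combination of the $w_i$ does not increase its norm. Indeed, a non-zero $w_i=\pm(\delta_a-\delta_b)$ with $a<b$ may be replaced by any of the vectors $\pm(\delta_{s_{j-1}}-\delta_{s_j})$, where $a=s_0<\dots<s_l=b$, without changing the norm. The average of these $l$ vectors is $w_i/l$, and we let $l\to\infty$. It follows that $\nm{\sum w_i}\leq2\nm{\sum\varepsilon_iw_i}$ for all signs. Hence
$$\nm{x-\alpha x}\leq4TN^{1/p-1},$$
and $(T_X)$ fails. For the last assertion, take for $Y$ a non-reflexive space of type $2$ \cite{Jam2}.
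\end{proof}

\subsection*{The case of finite cotype}
It was recently shown in \cite{Univ} that the Lipschitz-free space over the $\theta$-snowflake of any metric space has cotype $q$ for all $q>2/(1-\theta)$. Lemma~\ref{lem:cotype} below is a variant of that estimate, with the same exponent, and the credit for the phenomenon belongs there. We need a reflexive space, which Lipschitz-free spaces of infinite dimension never are, so we give a full proof.

Fix $q>2$ and $0<\theta<1$ with $q(1-\theta)>2$. Below, $C$ denotes constants that depend only on $\theta$ and $q$. Let $P_n$ be the set of functions $f\colon\N\to[0,1]$ with at most $n$ non-zero values. It is compact in the product topology, and $S_\infty$ acts on it. For $\varphi\colon P_n\to\R$ with $\varphi(0)=0$, put
$$|\varphi|_0=\sup|\varphi|,\qquad|\varphi|_1=\sum_{j\in\N}\Lip_j(\varphi),$$
where $\Lip_j(\varphi)$ is the Lipschitz constant of $\varphi$ over pairs that differ only in the coordinate $j$. Going from $f$ to $f'$ through $\min(f,f')$, one coordinate at a time, we get
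\begin{equation}\label{eq:lip}
|\varphi(f)-\varphi(f')|\leq\sum_j\Lip_j(\varphi)\,|f(j)-f'(j)|\leq|\varphi|_1\nm{f-f'}_\infty.
\end{equation}
So the space $A_1$ of functions with $|\varphi|_1<\infty$ is contained in the space $A_0$ of continuous functions vanishing at $0$, and $|\varphi|_0\leq|\varphi|_1$. The unit ball of $A_1$ is compact for pointwise convergence. By Grothendieck's theorem, it is weakly compact in $A_0$.

Let $Z_n=(A_0,A_1)_{\theta,2}$ be the real interpolation space, with the norm
$$\nm\varphi=\inf\Big\{\Big(\sum_{k\in\Z}J_k(\varphi_k)^2\Big)^{1/2}:\varphi=\sum_{k\in\Z}\varphi_k\Big\},\qquad J_k(\psi)=\max\big(2^{k\theta}|\psi|_0,\,2^{-k(1-\theta)}|\psi|_1\big).$$
The series here converge absolutely in $A_0$. Since the inclusion $A_1\to A_0$ is weakly compact, $Z_n$ is reflexive \cite{DFJP,Bea}. Shifting the index $k$ shows that
\begin{equation}\label{eq:shift}
\Big\|\sum_k\varphi_k\Big\|\leq C\,\big\|(2^{k\theta}|\varphi_k|_0)_k\big\|_2^{1-\theta}\,\big\|(2^{-k(1-\theta)}|\varphi_k|_1)_k\big\|_2^\theta.
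\end{equation}
Let $X_n=Z_n^*$.

\begin{lem}\label{lem:cotype}
The space $X_n$ has cotype $q$, with a constant independent of $n$.
\end{lem}
\begin{proof}
Given $x_1,\dots,x_N\in X_n$, take $\varphi_i=\sum_k\varphi_{ik}$ in $Z_n$ with $\ip{\varphi_i,x_i}=\nm{x_i}$ and $\sum_kJ_k(\varphi_{ik})^2\leq4$. Put $s_k=(\sum_iJ_k(\varphi_{ik})^2)^{1/2}$, so that $\nm{(s_k)}_2\leq2\sqrt N$. Let $\lambda\geq1$.

For a choice of signs $\varepsilon$, let $S_{\varepsilon k}=\sum_i\varepsilon_i\varphi_{ik}$, and let $\psi_{\varepsilon k}$ be its truncation at the levels $\pm\lambda s_k2^{-k\theta}$. Both $\psi_{\varepsilon k}$ and $S_{\varepsilon k}-\psi_{\varepsilon k}$ are obtained by composing $S_{\varepsilon k}$ with a $1$-Lipschitz function fixing $0$. So both have $|\cdot|_1$-norm at most $2^{k(1-\theta)}\sqrt N s_k$. By \eqref{eq:shift}, the function $\psi_\varepsilon=\sum_k\psi_{\varepsilon k}$ satisfies
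$$\nm{\psi_\varepsilon}\leq C\lambda N^{(1+\theta)/2}.$$

Now let $\rho_{ik}=\E\,\varepsilon_i(S_{\varepsilon k}-\psi_{\varepsilon k})$, so that $\sum_k\rho_{ik}=\varphi_i-\E\,\varepsilon_i\psi_\varepsilon$. The same bound on $|\cdot|_1$ holds for $\rho_{ik}$. Hoeffding's inequality, applied at each point of $P_n$, gives $|\rho_{ik}|_0\leq2e^{-\lambda^2/2}s_k2^{-k\theta}$. By \eqref{eq:shift} again,
$$\nm{\varphi_i-\E\,\varepsilon_i\psi_\varepsilon}\leq Ce^{-(1-\theta)\lambda^2/2}N^{(1+\theta)/2}.$$
This is at most $\frac12$ for a suitable $\lambda\leq C\sqrt{\log2N}$. Consequently,
$$\frac12\sum_i\nm{x_i}\leq\E\Big\langle\psi_\varepsilon,\sum_i\varepsilon_ix_i\Big\rangle\leq C\sqrt{\log2N}\,N^{(1+\theta)/2}\,\E\Big\|\sum_i\varepsilon_ix_i\Big\|.$$
Arrange the $x_i$ by decreasing norm, and apply this inequality to the first $k$ of them. We get $\nm{x_k}\leq C\sqrt{\log2k}\,k^{-(1-\theta)/2}\,\E\nm{\sum_{i\leq N}\varepsilon_ix_i}$. The $q$-th powers of these coefficients are summable.
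\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(2)]
Let $\delta_f\in X_n$ be evaluation at $f\in P_n$. Applying \eqref{eq:lip} to the terms of a decomposition and summing two geometric series gives
$$\nm{\delta_f-\delta_{f'}}\leq C\nm{f-f'}_\infty^\theta.$$
The function $f\mapsto f(0)$ has norm at most one in $Z_n$, so $\nm{\delta_f}\geq f(0)$.

The $\delta_f$ separate the points of the reflexive space $Z_n$, and hence span a dense subspace of $X_n$. Thus $X_n$ is separable. Each $\delta_f$ has an open stabilizer, so the isometric action of $S_\infty$ on $X_n$ is continuous. If $g_k\in S_\infty$ sends every integer to infinity as $k\to\infty$, then $g_kf\to0$ in $P_n$, and $g_k\delta_f\to0$ weakly. Hence $X_n$ has no non-zero invariant vectors.

The $\ell^2$-sum $X$ of the $X_n$ is therefore a separable reflexive space, with a representation of $S_\infty$ that has no non-zero invariant vectors. It has cotype $q$, by Lemma~\ref{lem:cotype} and Minkowski's inequality.

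Given a compact set $K\subseteq S_\infty$, define finite sets $F_0=\{0\}$ and $F_{i+1}=F_i\cup KF_i\cup K^{-1}F_i$. Let $f=\frac1N\sum_{i<N}1_{F_i}$, which lies in some $P_n$. For $g\in K$ we have $F_{i-1}\subseteq gF_i\subseteq F_{i+1}$, with $F_{-1}=\emptyset$. So $\nm{gf-f}_\infty\leq1/N$. Thus $\nm{\delta_f}\geq1$, while $\nm{g\delta_f-\delta_f}\leq CN^{-\theta}$ for all $g\in K$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Non-trivial type and superreflexivity pass from $Y$ to all members of $\mathcal C(Y)$. So Theorem~\ref{A} gives both positive statements.

If $Y$ has trivial type, it contains the spaces $\ell^1_n$ almost isometrically \cite{MP}. Every finite-dimensional space is almost isometric to a quotient of some $\ell^1_n$. Hence $\mathcal C(Y)$ contains all Banach spaces, and Theorem~\ref{C}(2) applies. If $Y$ has non-trivial type but is not superreflexive, Theorem~\ref{C}(1) applies.
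\end{proof}

\end{document}
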